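\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{thrm}{Theorem}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thrm]{Remark}
\renewcommand{\labelenumi}{\textup{\alph{enumi})}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\n}{\mathbf n}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\renewcommand{\O}{\mathcal O}
\newcommand{\bulk}{\textup{bulk}}
\newcommand{\edge}{\textup{edge}}
\newcommand{\far}{\textup{far}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Universality beyond the Coulomb interaction]{Bulk and edge universality for planar gases beyond the Coulomb interaction}
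\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles in the complex plane whose pair interaction has the same short-distance singularity as that of the eigenvalues of the Ginibre ensemble, but is otherwise general. The Yukawa gas and the gas of Pearl vortices are examples. No determinantal formula is available for these ensembles. Assuming that the equilibrium measure is unique, we prove that all local correlation functions converge to those of the Ginibre process at every bulk point. No convexity, smallness or analyticity is required. If the equilibrium measure is non-degenerate, we obtain the error function kernel at every regular boundary point, whatever the global shape of the droplet. We also exhibit a critical double-trace ensemble with a different edge limit.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Two point processes describe the generic local behavior of the eigenvalues of large complex non-Hermitian matrices. One is the Ginibre process in the bulk of the spectrum \cite{Ginibre}, and the other is the error function process at its boundary \cite{FH}. Both are known to be insensitive to the distribution of the matrix entries and, for normal matrices, to the confining potential.

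In statistical mechanics there is a third ingredient to vary, namely the interaction. The eigenvalues of a random normal matrix repel each other through an exactly logarithmic potential. Vortices in a superconductor or charges in a thin film do so only at short distances, and the potential is screened further out. On the real line, G\"otze and Venker \cite{GV} proposed that the local universality class should depend only on the order to which the pair weight vanishes on the diagonal. They proved this for analytic interactions in sufficiently convex fields, see also \cite{Venker,KV}. To our knowledge the corresponding question in the plane has remained open, even for the Yukawa potential in a quadratic field. This article answers it for the repulsion exponent $2$, in the bulk and at the edge.

To define the model, put $G(z,w):=-\log|z-w|^2$ and $g:=G+h$, and consider the probability density on $\C^N$
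\begin{align}\label{model}
P_N(z):=\frac1{Z_N}\prod_{i<j}|z_i-z_j|^2\exp\Big[-\sum_{i<j}h(z_i,z_j)-N\sum_{j=1}^NV(z_j)\Big].
\end{align}
For $h=0$ this is the eigenvalue density of a random normal matrix. We assume throughout that the following holds for some $\alpha\in(0,1)$.
\begin{itemize}
\item[(A1)] $V:\C\to\R$ is locally of class $C^{2,\alpha}$, and $V(z)/\log|z|\to\infty$ as $|z|\to\infty$.
\item[(A2)] $h:\C^2\to\R$ is symmetric, continuous and $C^3$ off the diagonal. It satisfies $|h(z,w)|\le C\log(2+|z|+|w|)$ and
\begin{align*}
|\Delta_zh(z,w)|\le C(1+|z-w|^{\alpha-2}),\qquad|\nabla_z\Delta_zh(z,w)|\le C(1+|z-w|^{\alpha-3}).
\end{align*}
\item[(A3)] The energy $I(\sigma):=\frac12\iint\big(g(z,w)+V(z)+V(w)\big)d\sigma(z)d\sigma(w)$ has only one minimizer $\mu$ among probability measures on $\C$.
\end{itemize}
Here $\Delta=\partial_x^2+\partial_y^2$. Note that $h$ may have a cusp like $|z-w|^\alpha$, and that neither its sign nor its size is restricted.

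We collect some standard facts about $\mu$. Write $g_\sigma(z):=\int g(z,w)d\sigma(w)$, and likewise $G_\sigma$ and $h_\sigma$. By the Euler--Lagrange inequalities, a minimizer $\mu$ has compact support $S$, the \emph{droplet}, and it is the logarithmic equilibrium measure in the field $Q:=V+h_\mu$ \cite[Theorem I.3.3]{ST}. Since $Q$ is locally in $W^{2,p}$ for some $p>1$, we have \cite{HM}
\begin{align*}
d\mu=\varrho\,1_S\,dz,\qquad\varrho:=\frac{\Delta Q}{4\pi},
\end{align*}
where $dz$ is Lebesgue measure. Locally, $|\varrho|\le C+C\,|\cdot|^{\alpha-2}*(\varrho1_S)$. Finitely many applications of Young's inequality show that $\varrho$ is locally bounded, and (A2) then shows that it is locally $\alpha$-H\"older. For a suitable constant $c_\mu$, the continuous function
\begin{align*}
\zeta:=V+g_\mu-c_\mu
\end{align*}
is non-negative and vanishes on $S$. Its zero set $S^*$ is compact.

The correlation functions of \eqref{model} are
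\begin{align*}
\rho_N^k(z_1,\dots,z_k):=\frac{N!}{(N-k)!}\int_{\C^{N-k}}P_N(z)\,dz_{k+1}\cdots dz_N .
\end{align*}
Our first result concerns the interior of the droplet.

\begin{thrm}[Bulk universality]\label{thm_bulk}
Let $z_0$ be an interior point of $S$ with $\varrho(z_0)>0$, and set $\lambda_N:=\sqrt{\pi\varrho(z_0)N}$. For every $k\ge1$, uniformly for $\xi_1,\dots,\xi_k$ in compact subsets of $\C$,
\begin{align*}
\lim_{N\to\infty}\lambda_N^{-2k}\rho_N^k\Big(z_0+\frac{\xi_1}{\lambda_N},\dots,z_0+\frac{\xi_k}{\lambda_N}\Big)=\det\big(K_\bulk(\xi_i,\xi_j)\big)_{i,j\le k},
\end{align*}
where
\begin{align*}
K_\bulk(\xi,\omega):=\frac1\pi\exp\Big[\xi\bar\omega-\frac{|\xi|^2+|\omega|^2}2\Big].
\end{align*}
\end{thrm}

At the boundary we need two definitions. A point $z_0\in\partial S$ is \emph{regular}, with outer normal $\n\in\C$, $|\n|=1$, if $\varrho(z_0)>0$ and for some $\theta>0$
\begin{align}\label{regular}
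\zeta(z_0+\n z)=2\pi\varrho(z_0)(\Re z)_+^2+\O(|z|^{2+\theta}),\qquad z\to0 .
\end{align}
The measure $\mu$ is \emph{non-degenerate} if there are a bounded open set $\Omega\supset S^*$ and $\kappa>0$ such that
\begin{align}\label{nondeg}
\int g_\nu\,\nu\,dz\ge\kappa\int G_\nu\,\nu\,dz
\end{align}
for all bounded real functions $\nu$ that vanish outside $\Omega$ and have integral zero. The left-hand side is the second variation of $I$.

\begin{thrm}[Edge universality]\label{thm_edge}
Let $\mu$ be non-degenerate and let $z_0$ be a regular boundary point with outer normal $\n$. With $\lambda_N$ as above, for every $k\ge1$ and uniformly for $\xi_1,\dots,\xi_k$ in compact subsets of $\C$,
\begin{align*}
\lim_{N\to\infty}\lambda_N^{-2k}\rho_N^k\Big(z_0+\frac{\n\xi_1}{\lambda_N},\dots,z_0+\frac{\n\xi_k}{\lambda_N}\Big)=\det\big(K_\edge(\xi_i,\xi_j)\big)_{i,j\le k},
\end{align*}
where
\begin{align*}
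K_\edge(\xi,\omega):=\frac12\erfc\Big(\frac{\xi+\bar\omega}{\sqrt2}\Big)K_\bulk(\xi,\omega).
\end{align*}
\end{thrm}

\begin{remark}\leavevmode
\begin{enumerate}
\item Condition \eqref{regular} holds if $S$ is a $C^{1,\theta}$ domain near $z_0$, with $\theta\le\alpha$. Indeed, $\Delta\zeta=4\pi\varrho$ off $S$ and $\nabla\zeta=0$ on $S$, so the boundary Schauder estimates apply to the components of $\nabla\zeta$. Nothing is assumed about the rest of $\partial S$. The droplet may have several components, holes and singular boundary points.
\item Suppose that $g$ is a function of $z-w$ whose Fourier transform is at least $c/(1+|k|^2)$. Then the left-hand side of \eqref{nondeg} dominates $\|\nu\|_{H^{-1}}^2$. By Poincar\'e's inequality, this norm dominates $\int G_\nu\nu$ for $\nu$ of integral zero on any fixed disc. So \eqref{nondeg} holds, and (A3) follows from strict convexity. The same is true whenever $h$ is positive definite.
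\item Part b) covers the Yukawa potential and the potential of Pearl \cite{Pearl},
\begin{align*}
g=2K_0(|z-w|)\qquad\text{and}\qquad g=2\int_0^\infty\frac{e^{-t|z-w|}}{\sqrt{1+t^2}}\,dt,
\end{align*}
where $K_0$ is the modified Bessel function. Their Fourier transforms are $4\pi/(1+|k|^2)$ and $4\pi/(|k|+|k|^2)$. We have $\Delta_zh=g$ in the first case and $\Delta_zh=2/|z-w|-g$ in the second, so (A2) holds. Both theorems therefore apply to these gases for every $V$ satisfying (A1). In both cases $\Delta_zh\ge0$. If $V$ is radial with $\Delta V>0$, then so is $Q$. The droplet is then a disc, and the theorems give the local limit at each of its points.
\end{enumerate}
\end{remark}

We now compare these results with earlier work. For $h=0$, bulk universality is due to Ameur, Hedenmalm and Makarov \cite{AHM} and Berman \cite{Berman}. Edge universality for $h=0$ was proved by Hedenmalm and Wennman \cite{HW}, and extended to droplets with several components by Cronvall and Wennman \cite{CW}. These two works assume a real-analytic potential and analytic boundary curves, whereas Theorem \ref{thm_edge} needs only (A1) and \eqref{regular} when $h=0$. For matrices with independent entries we refer to \cite{TV,CES}.

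For $h\ne0$, the closest planar result we know is that of Akemann, Cikovic and Venker \cite{ACV}. They obtain bulk limits for Gaussian ensembles with a constraint on $\Tr JJ^*$, including a normal matrix model with the rank one interaction $|z|^2|w|^2$. For general interactions there is a large deviation principle on the global scale \cite{CGZ}. The Yukawa gas was studied in \cite{BBNY}, where free energies and fluctuations are the objects of interest and local limits are not identified.

The role of non-degeneracy is to fix the position of the boundary on the scale $N^{-1/2}$. The next result shows what can happen at a mean-field critical point.

\begin{thrm}[A critical ensemble]\label{thm_critical}
Let $z_1,\dots,z_N$ be the eigenvalues of a random matrix $J\in\C^{N\times N}$ with density proportional to
\begin{align*}
\exp\big[-N\Tr JJ^*+|\Tr J|^2-|\Tr J^2|^2\big].
\end{align*}
Then the point process $\{\sqrt N(z_j-1)\}$ converges in distribution to $\Xi+\tau$. Here $\Xi$ is determinantal with kernel $K_\edge$, and $\tau\in\C$ is independent of $\Xi$ with density proportional to $e^{-|\tau|^4/3}$.
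\end{thrm}

\begin{remark}
The energy of this model is that of $V=|z|^2$ and $h=2\Re(z^2\bar w^2-z\bar w)$. The circular law is its only minimizer, but a translation by $t$ costs only $|t|^4$. The model is not literally of the form \eqref{model} under (A2), because $h$ grows polynomially and the terms $i=j$ are included.
\end{remark}

We close this section by describing the proofs. As in \cite{GV,ACV}, we compare the correlation functions with averages of determinantal ones. In those papers the average comes from a Gaussian linearization of the interaction. Here it comes from conditioning on the particles outside a small disc, a device familiar from one-dimensional log-gases \cite{BEY}. The disc contains so few particles that $h$ is negligible inside it. The price is a hard wall and a rough random external field.

Section \ref{sec_rigidity} controls this field, by showing that the total potential follows its equilibrium profile up to an error $\O(\log^2N)$. Its first estimates use mean value inequalities in the manner of Ameur \cite{Ameur} and Thoma \cite{Thoma}. For $h=0$, sharper results on the maximum of the potential in the bulk are in \cite{LLZ,Peilen}. Section \ref{sec_kernel} shows that the existence of one polynomial of the right size determines the local limit of a determinantal ensemble. In Section \ref{sec_proof} this polynomial is built from the particles of a typical configuration, which yields Theorems \ref{thm_bulk} and \ref{thm_edge}. Theorem \ref{thm_critical} is proved in Section \ref{sec_critical}.

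\section{Typical Configurations and Rigidity}\label{sec_rigidity}

Fix $z_0$ as in one of the two main theorems. Constants $C,c>0$ do not depend on $N$ or on the configuration, and $N$ is always large. We write $D(z,r)$ for the open disc and set
\begin{align*}
\Lambda:=(\log N)^2,\qquad\ell:=\sqrt{\Lambda/N},\qquad L:=(\log N)^5,\qquad D_N:=D(z_0,L/\lambda_N).
\end{align*}
For a configuration $z_1,\dots,z_N$ with empirical measure $\mu_N$, define
\begin{align*}
\Phi:=NV+\sum_ih(\cdot,z_i),\qquad u:=\Phi+\sum_iG(\cdot,z_i),\qquad u_j:=NV+\sum_{i\ne j}g(\cdot,z_i).
\end{align*}
Given the other particles, $z_j$ has the density $p_j:=e^{-u_j}/\int e^{-u_j}$.

Let $M_rf(z)$ be the mean of $f$ over $D(z,r)$. Green's formula gives
\begin{align}\label{green}
M_rf-f=k_r*\Delta f,\qquad k_r(y):=\frac1{2\pi}\Big(\log\frac r{|y|}-\frac12+\frac{|y|^2}{2r^2}\Big)1_{\{|y|<r\}}.
\end{align}
We have $0\le k_r(y)\le\frac1{2\pi}\log_+(r/|y|)$, and $k_r(y)\ge c$ for $|y|\le r/2$. Recall also that $\Delta G(\cdot,w)=-4\pi\delta_w$.

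Since $h(\cdot,w)$ is bounded near $w$, its distributional Laplacian has no singular part. This Laplacian is locally bounded in $L^p$ for $p<2/(2-\alpha)$, so $h$ is locally $\alpha/2$-H\"older. Distinguishing the cases $|z-w|\ge2r$ and $|z-w|<2r$, we get from (A2) and \eqref{green}, for $r\le1$,
\begin{align}\label{h_mean}
r^{-2}\big|M_rh(\cdot,w)(z)-h(z,w)\big|+M_r|\Delta h(\cdot,w)|(z)\le C\big(1+(r+|z-w|)^{\alpha-2}\big).
\end{align}

Let $d$ be a metric for weak convergence. Given $R$ and a sequence $\varepsilon_N\to0$, we call a configuration \emph{typical} if
\begin{itemize}
\item[(T1)] $|z_j|\le R$ for all $j$,
\item[(T2)] $u_j(z_j)\le u_j(z)+\Lambda$ for all $j$ and all $|z|\le R+2$,
\item[(T3)] $d(\mu_N,\mu)\le\varepsilon_N$,
\item[(T4)] $\dist(z_j,\partial D_N)\ge e^{-\Lambda}$ for all $j$.
\end{itemize}
We take $R$ so large that $D(0,R)$ contains $S^*$, and also $\Omega$ in the non-degenerate case. We put $\Sigma:=\overline{D(0,R+1)}$.

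\begin{lemma}\label{lem_typical}\leavevmode
\begin{enumerate}
\item Let $r_0:=N^{-1/\alpha}$. For arbitrary positions of the particles and $|z|\le R+2$, we have $e^{-u_j(z)}\le CM_{r_0}e^{-u_j}(z)$.
\item $R$ and $\varepsilon_N$ can be chosen such that a configuration is typical with probability at least $1-e^{-\Lambda/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithmic terms of $u_j$ are superharmonic. Hence \eqref{h_mean} gives $M_{r_0}u_j(z)\le u_j(z)+CNr_0^\alpha=u_j(z)+C$, and a) follows from Jensen's inequality.

For (T1), suppose that $|z|\ge2$ and $|z_i|\le|z|$ for all $i\neq j$. Then $u_j(z)\ge N(V(z)-C\log|z|)$ and $M_1u_j(0)\le CN\log|z|$. By Jensen's inequality and (A1), $p_j(z)\le|z|^{-2N}$ if $|z|\ge R$ and $R$ is large. Applying this to the outermost particle, we see that (T1) fails with probability at most $N\int_{|z|>R}|z|^{-2N}dz\le e^{-N}$.

By a), $p_j\le CN^{2/\alpha}$ on $|z|\le R+2$. So (T4) fails with probability at most $N^Ce^{-\Lambda}$. The event that $|z_j|\le R$ and $p_j(z_j)<e^{-\Lambda/2}$ has probability at most $\pi R^2e^{-\Lambda/2}$. If (T1) holds and none of these $N$ events occurs, then
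\begin{align*}
u_j(z_j)-u_j(z)=\log\frac{p_j(z)}{p_j(z_j)}\le\frac\Lambda2+C\log N\le\Lambda,\qquad|z|\le R+2 .
\end{align*}

Finally, $\mu_N$ satisfies a large deviation principle with speed $N^2$ and good rate function $I-\min I$ \cite[Theorem 1.1]{CGZ}. The approximation hypothesis of that theorem holds by truncation and mollification, and its other hypotheses follow from (A1) and (A2). By (A3), for each $\varepsilon>0$ the event $d(\mu_N,\mu)>\varepsilon$ eventually has probability at most $e^{-N}$. A diagonal argument provides $\varepsilon_N$.
\end{proof}

The rest of this section is deterministic. We fix an arbitrary sequence of typical configurations with $N\to\infty$, and let $n(z,r)$ be the number of particles in $\overline{D(z,r)}$.

\begin{lemma}\label{lem_count}
For all $z\in\C$ and $r\ge\ell$,
\begin{align}\label{count}
n(z,r)\le CNr^2,\qquad\sum_{|z_i-z|\le r}(\ell+|z-z_i|)^{\alpha-2}\le CNr^\alpha .
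\end{align}
Moreover, $N^{-1}M_\ell\Delta\Phi\to4\pi\varrho$ uniformly on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\Theta<\infty$ be the supremum of $n(z,r)/(Nr^2)$ over $z\in\C$ and $r\ge\ell$. A dyadic decomposition bounds the sum in \eqref{count} by $C\Theta Nr^\alpha$, so for \eqref{count} it suffices to bound $\Theta$.

Fix $\delta\in(0,1)$. Suppose that $\ell\le r\le\delta/4$ and that $\overline{D(z,r)}$ contains a particle $z_j$. By (T2), \eqref{green} and \eqref{h_mean},
\begin{align*}
-\Lambda\le M_{4r}u_j(z_j)-u_j(z_j)\le CNr^2\big(\Theta\delta^\alpha+\delta^{\alpha-2}\big)-c\big(n(z,r)-1\big).
\end{align*}
Here we have separated the particles within distance $\delta$ of $z_j$ from the others. Since $1\le\Lambda\le Nr^2$, it follows that $n(z,r)\le CNr^2(\Theta\delta^\alpha+\delta^{-2})$. The same bound is trivial for $r>\delta/4$. Thus $\Theta\le C\delta^\alpha\Theta+C\delta^{-2}$ with $C$ independent of $\delta$, and a small fixed $\delta$ gives $\Theta\le C$.

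For the last assertion, multiply $\Delta_zh(z,w)$ by a continuous cutoff that vanishes for $|z-w|\le\delta/2$ and equals $1$ for $|z-w|\ge\delta$. For the resulting continuous kernel, uniform convergence follows from (T1) and (T3). By \eqref{h_mean} and \eqref{count}, the remainder contributes $\O(\delta^\alpha)$ to $N^{-1}M_\ell\Delta\Phi$. It also contributes $\O(\delta^\alpha)$ to $\varrho$. Now let $\delta\to0$.
\end{proof}

In particular, the right-hand side of \eqref{h_mean} summed over $w=z_1,\dots,z_N$ is $\O(N)$ for $r\ge\ell$. We will use this repeatedly. Define
\begin{align*}
v:=M_\ell u,\qquad m:=\min_\Sigma v,\qquad\sigma_N:=\frac1{N\pi\ell^2}\sum_j1_{D(z_j,\ell)}.
\end{align*}
Then $v$ is continuous and $\Delta v=M_\ell\Delta\Phi-4\pi N\sigma_N$.

\begin{lemma}\label{lem_levels}\leavevmode
\begin{enumerate}
\item On $\Sigma$ we have $v=N(V+g_{\sigma_N})+\O(\Lambda)$, $\Phi=N(V+h_{\sigma_N})+\O(\Lambda)$ and
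\begin{align}\label{u_v}
v-C\Lambda\le u\le v+C\Lambda+2\sum_i\log_+\frac{\ell}{|\cdot-z_i|}.
\end{align}
\item $u_j(z_j)\le m+C\Lambda$ for all $j$, and $v\le m+C\Lambda$ on $\supp\sigma_N$.
\item $\int(v-m)d\mu=o(N)$, and each neighborhood of $S^*$ eventually contains $\supp\sigma_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{h_mean} and Lemma \ref{lem_count}, $M_\ell\Phi-\Phi=\O(N\ell^2)=\O(\Lambda)$ on $\Sigma$. As $h$ is symmetric, the same argument gives $Nh_{\sigma_N}-Nh_{\mu_N}=\O(\Lambda)$. Together with $M_\ell G_{\mu_N}=G_{\sigma_N}$ and \eqref{green}, this proves a).

For b), note that $-C\le M_\ell g(\cdot,z_j)\le C\log N$ on $\Sigma$. Averaging (T2) gives $u_j(z_j)\le v(y)+\Lambda+C$ for all $y\in\Sigma$, which is the first claim. The function $f:=u_j-u_j(z_j)+\Lambda$ is non-negative on $D(z_j,2\ell)$. So for $|z-z_j|\le\ell$,
\begin{align*}
M_\ell f(z)\le4M_{2\ell}f(z_j)\le4\big(f(z_j)+CN\ell^2\big)\le C\Lambda .
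\end{align*}
Hence $v(z)\le u_j(z_j)+C\Lambda\le m+C\Lambda$.

For c), observe that $\sigma_N\to\mu$ weakly. Since $g_\mu$ is continuous, a) gives
\begin{align*}
\frac1N\int v\,d\mu=\int V\,d\mu+\int g_\mu\,d\sigma_N+o(1)\to c_\mu .
\end{align*}
Since $g$ is lower semicontinuous, $y_N\to y$ in $\Sigma$ implies
\begin{align}\label{descent}
\liminf v(y_N)/N\ge c_\mu+\zeta(y)\ge c_\mu .
\end{align}
As $m\le\int v\,d\mu$, it follows that $m/N\to c_\mu$, which gives the first claim. By b) and \eqref{descent}, every limit point $y$ of points $y_N\in\supp\sigma_N$ has $\zeta(y)=0$.
\end{proof}

So $v$ is almost minimal wherever there are particles. This determines $v$ to the same accuracy elsewhere.

\begin{prop}\label{prop_rigidity}\leavevmode
\begin{enumerate}
\item In the situation of Theorem \ref{thm_bulk}, $0\le v-m\le C\Lambda$ on a fixed neighborhood of $z_0$.
\item If $\mu$ is non-degenerate, then $|v-m-N\zeta|+|\Phi-NQ|\le C\Lambda$ on $\Sigma$.
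\end{enumerate}
\end{prop}

Part b) rests on the following stability estimate, which needs no regularity of $S$.

\begin{lemma}\label{lem_stability}
Let $\mu$ be non-degenerate, and let $\sigma$ be a probability measure with bounded density and $\supp\sigma\subset\Omega$. Let $c_0\in\R$ and $\eta>0$. Suppose that $\psi:=g_{\sigma-\mu}-c_0$ satisfies $\psi\le\eta$ on $\supp\sigma$ and $\psi\ge-\eta$ on $S$. Then
\begin{align*}
|G_{\sigma-\mu}-c_0|+|h_{\sigma-\mu}|\le C\eta\quad\text{on }\Sigma,
\end{align*}
with $C$ independent of $\sigma$, $c_0$ and $\eta$.
\end{lemma}

\begin{proof}
Let $\nu$ be the density of $\sigma-\mu$. If $\nu=0$, then $|c_0|\le\eta$ and we are done. Otherwise we turn the two inequalities into a linear equation. Put $e:=2\eta\sgn\nu$. Almost everywhere, $\psi-e\le-\eta$ where $\nu>0$, and $\psi-e\ge\eta$ where $\nu<0$. Hence
\begin{align}\label{linear}
\nu=-a(\psi-e)
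\end{align}
for a bounded function $a\ge0$ that vanishes outside $\Omega$ and has positive integral. No constant below depends on $a$.

For a bounded function $f$ on $\Sigma$, let $\RR f$ be the unique minimizer of
\begin{align*}
W\mapsto\frac1{4\pi}\int|\nabla W|^2+\int a(W+f)^2
\end{align*}
in the space $H^1$ of the Riemann sphere. The map $\RR$ is linear. Truncating $W$ at the levels $\pm\sup_\Sigma|f|$ does not increase the functional, so
\begin{align}\label{contraction}
\|\RR f\|_\infty\le\sup_\Sigma|f| .
\end{align}
By the Euler--Lagrange equation, a bounded function $W$ equals $\RR f$ if and only if $\nu':=-a(W+f)$ has integral zero and $W-G_{\nu'}$ is constant.

Next, let $\chi\in C_c^\infty(\C)$ equal $1$ on $D(0,R+3)$. For $|z|\le R+2$ define
\begin{align*}
TW(z):=\int t(z,w)W(w)\,dw,\qquad t(z,w):=-\frac1{4\pi}\Delta_w\big(\chi(w)h(z,w)\big).
\end{align*}
Integration by parts gives $T1=0$, and $TG_{\nu'}=h_{\nu'}$ for bounded $\nu'$ supported in $\Sigma$. By (A2), $t(z,\cdot)$ is bounded in some $L^p$, $p>1$, uniformly in $z$. The Sobolev--Poincar\'e inequality and $T1=0$ thus give
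\begin{align}\label{T_bounds}
\sup_\Sigma|TW|\le C\min\big(\|W\|_\infty,\|\nabla W\|_2\big).
\end{align}
Since $t$ is also continuous off the diagonal, $z\mapsto t(z,\cdot)$ is continuous into $L^1$. Let $T'W$ be the mollification of $1_{D(0,R+2)}TW$ at a sufficiently small fixed scale. Then $T'W\in C_c^\infty(\C)$ and
\begin{align}\label{T_prime}
\sup_\Sigma|(T-T')W|\le\tfrac12\|W\|_\infty,\qquad\|\nabla T'W\|_2\le C\|W\|_\infty .
\end{align}

Now take $W:=G_\nu-c_0$. Then $\psi=W+TW$ on $\Sigma$, so \eqref{linear} says that $W=\RR(TW-e)$. By \eqref{contraction} and \eqref{T_prime}, the equation $W_1=\RR((T-T')W_1-e)$ has a solution with $\|W_1\|_\infty\le4\eta$. The difference $W_2:=W-W_1$ satisfies $W_2=\RR(TW_2+T'W_1)$. Therefore
\begin{align*}
\nu_2:=-a\,(W_2+TW_2+T'W_1)
\end{align*}
is admissible in \eqref{nondeg}, and $W_2-G_{\nu_2}$ is constant. Since $\nu_2\,(W_2+TW_2+T'W_1)\le0$ pointwise,
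\begin{align*}
\frac\kappa{4\pi}\|\nabla W_2\|_2^2&\le\int\nu_2\,(W_2+TW_2)\le-\int\nu_2\,T'W_1\\
&=-\frac1{4\pi}\int\nabla W_2\cdot\nabla T'W_1\le C\eta\|\nabla W_2\|_2 .
\end{align*}
So $\|\nabla W_2\|_2\le C\eta$. By \eqref{T_bounds}, $h_\nu=TW_1+TW_2$ is $\O(\eta)$ on $\Sigma$. Finally, \eqref{contraction} and $W=\RR(TW-e)$ give $\|W\|_\infty\le C\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_rigidity}]
For a) we use the quadratic growth argument from the theory of the obstacle problem \cite{Caffarelli}. Choose $\delta,c_1>0$ such that $B:=D(z_0,3\delta)\subset S$ and $\varrho\ge c_1$ on $B$. By Lemma \ref{lem_levels} b), there is $C_1$ such that $w:=(v-m-C_1\Lambda)_+$ vanishes on $\supp\sigma_N$. By Lemma \ref{lem_count},
\begin{align*}
\Delta w=M_\ell\Delta\Phi\ge4c_1N\quad\text{on the open set }B\cap\{w>0\}.
\end{align*}
Being continuous and non-negative, $w$ is therefore subharmonic on $B$. By Lemma \ref{lem_levels} c), $\int_Bw\le c_1^{-1}\int(v-m)d\mu=o(N)$. Hence $w=o(N)$ uniformly on $D(z_0,2\delta)$.

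Suppose that $w(y)>0$ for some $y\in D(z_0,\delta)$. The function $w(z)-c_1N|z-y|^2$ is subharmonic on $\{w>0\}\cap D(y,\delta)$ and positive at $y$. It is thus positive at a boundary point of this set, which must lie on the circle $|z-y|=\delta$. There $w>c_1N\delta^2$, a contradiction. So $w=0$ on $D(z_0,\delta)$.

For b), put $\sigma:=\sigma_N$ and $c_0:=m/N-c_\mu$. By Lemma \ref{lem_levels} a),
\begin{align*}
N\psi=v-m-N\zeta+\O(\Lambda),\qquad Nh_{\sigma-\mu}=\Phi-NQ+\O(\Lambda)\quad\text{on }\Sigma .
\end{align*}
We have $v\ge m$ and $\zeta=0$ on $S$. On $\supp\sigma_N$ we have $v\le m+C\Lambda$ and $\zeta\ge0$, and this set lies in $\Omega$ by Lemma \ref{lem_levels} c). So Lemma \ref{lem_stability} applies with $\eta=C\Lambda/N$ and gives the claim.
\end{proof}

\section{Asymptotics for the Determinantal Ensembles}\label{sec_kernel}

This section is independent of the previous one. We treat the bulk and the edge together, writing
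\begin{align*}
(q,K):=(0,K_\bulk)\qquad\text{or}\qquad(q,K):=\big(2(\Re\xi)_+^2,K_\edge\big).
\end{align*}
Let $\D=D(0,L')$, and let $A$ be bounded, holomorphic and zero-free on $\D$. Consider the density on $\D^n$ proportional to
\begin{align}\label{det_ensemble}
\prod_{i<j}|x_i-x_j|^2\prod_{j=1}^n|A(x_j)|^2e^{-|x_j|^2}.
\end{align}
The data $L'$, $A$ and $n$ depend on $N$. Let $\HH_N$ be the space of products of $A$ with polynomials of degree less than $n$. Extending functions by zero, we regard it as a subspace of $\mathcal L:=L^2(\C,e^{-|\xi|^2}d\xi)$. The ensemble \eqref{det_ensemble} is determinantal. Its kernel $K_N(\xi,\omega)$ is the reproducing kernel of $\HH_N$ multiplied by $e^{-(|\xi|^2+|\omega|^2)/2}$.

\begin{prop}\label{prop_kernel}
Let $L'\to\infty$, $1\le M=o(\sqrt{L'})$ and $n\le e^M$. Suppose that for each $N$ there are a polynomial $p$ of degree $n$ with distinct zeros $\xi_1,\dots,\xi_n\in\D$ and a circle $\Gamma=\{|\xi|=r\}$, $L'/4\le r\le L'/2$, such that $\Psi:=Ap$ satisfies
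\begin{itemize}
\item[(i)] $|\Psi(\xi)|^2e^{-|\xi|^2}\le e^{M-q(\xi)}$ on $\D$,
\item[(ii)] $|\Psi(\xi)|^2e^{-|\xi|^2}\ge e^{-M-q(\xi)}$ on $\Gamma$,
\item[(iii)] $|\Psi'(\xi_j)|^2e^{-|\xi_j|^2}\ge e^{-M}$ and $\dist(\xi_j,\Gamma\cup\partial\D)\ge e^{-M}$ for all $j$.
\end{itemize}
Then $K_N\to K$ locally uniformly on $\C^2$.
\end{prop}

We first describe the limiting space $\HH$. In the bulk it is the Fock space of all entire functions in $\mathcal L$. By the Bargmann transform, these are exactly the functions
\begin{align}\label{bargmann}
f(\xi)=e^{-\xi^2/2}F(\xi),\quad F(\xi)=\int_\R e^{\xi t}\varphi(t)\,dt,\quad\|f\|^2=\pi\sqrt{2\pi}\int_\R|\varphi(t)|^2e^{t^2/2}dt<\infty .
\end{align}
Note that $|f(\xi)|^2e^{-|\xi|^2}=|F(\xi)|^2e^{-2(\Re\xi)^2}$. At the edge, $\HH$ is the subspace on which $\supp\varphi\subset(-\infty,0]$. Its reproducing kernel is
\begin{align*}
\frac{e^{-(\xi^2+\bar\omega^2)/2}}{\pi\sqrt{2\pi}}\int_{-\infty}^0e^{(\xi+\bar\omega)t-t^2/2}dt=\frac{e^{\xi\bar\omega}}{2\pi}\erfc\Big(\frac{\xi+\bar\omega}{\sqrt2}\Big).
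\end{align*}
So in both cases $K$ is the weighted reproducing kernel of $\HH$. The next two lemmas hold under the hypotheses of the proposition.

\begin{lemma}\label{lem_lower}
Every $f\in\HH$ is the limit in $\mathcal L$ of a sequence $f_N\in\HH_N$.
\end{lemma}

\begin{proof}
The functions $f\in\HH$ with
\begin{align}\label{decay}
|f(\xi)|^2e^{-|\xi|^2}\le C_f\exp\big[-q(\xi)-c_f\sqrt{|\xi|}\big]
\end{align}
for some $C_f,c_f>0$ are dense. In the bulk, take polynomials. At the edge, take $\varphi$ smooth, supported in some interval $[-t_0,0]$, and with $|\varphi^{(k)}|\le C^{k+1}(k!)^2$ for all $k$. Such $\varphi$ are dense, by convolution with a Gevrey bump function. Integrating by parts about $c\sqrt{|\xi|}$ times in \eqref{bargmann} gives $|F(\xi)|\le C\exp[t_0(\Re\xi)_--c\sqrt{|\xi|}]$, which implies \eqref{decay}.

It thus suffices to approximate $f$ satisfying \eqref{decay}. We interpolate it at the zeros inside $\Gamma$:
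\begin{align*}
f_N(\xi):=\sum_{|\xi_j|<r}\frac{f(\xi_j)\,\Psi(\xi)}{\Psi'(\xi_j)(\xi-\xi_j)}\in\HH_N .
\end{align*}
The residue theorem gives, for $\xi\in\D\setminus\Gamma$,
\begin{align*}
f(\xi)1_{\{|\xi|<r\}}-f_N(\xi)=\frac{\Psi(\xi)}{2\pi i}\oint_\Gamma\frac{f(\omega)}{\Psi(\omega)}\frac{d\omega}{\omega-\xi}.
\end{align*}
By (ii) and \eqref{decay}, $|f/\Psi|\le Ce^{M/2-c\sqrt{L'}}$ on $\Gamma$. By (i), $|\Psi(\xi)|e^{-|\xi|^2/2}\le e^{M/2}$. The function $\xi\mapsto\oint_\Gamma|d\omega|/|\omega-\xi|$ has only a logarithmic singularity at $\Gamma$, and by scaling its norm in $L^2(\D,d\xi)$ is $\O(L')$. Hence
\begin{align*}
\|f1_{\{|\xi|<r\}}-f_N\|\le CL'e^{M-c\sqrt{L'}}\to0 .
\end{align*}
Since $f1_{\{|\xi|<r\}}\to f$ in $\mathcal L$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem_upper}
If $f_N\in\HH_N$, $\|f_N\|\le1$, and $f_N\to f$ weakly in $\mathcal L$ along a subsequence, then $f\in\HH$.
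\end{lemma}

\begin{proof}
The mean value inequality for $\omega\mapsto f_N(\xi+\omega)e^{-\bar\xi\omega}$ gives
\begin{align}\label{pointwise}
|f_N(\xi)|^2e^{-|\xi|^2}\le Cs^{-2}\qquad\text{if }s\le1\text{ and }D(\xi,s)\subset\D .
\end{align}
So the convergence is locally uniform and $f$ is entire. This settles the bulk case.

At the edge we use Lagrange's formula at all $n$ zeros,
\begin{align*}
f_N(\xi)=\sum_{j=1}^n\frac{f_N(\xi_j)\,\Psi(\xi)}{\Psi'(\xi_j)(\xi-\xi_j)}.
\end{align*}
By (iii) and \eqref{pointwise}, $|f_N(\xi_j)/\Psi'(\xi_j)|^2\le Ce^{3M}$. With (i), (iii) and $n\le e^M$ we obtain $|f_N|^2e^{-|\xi|^2}\le Ce^{8M-q}$ on $\Gamma$. Thus $F_N:=e^{\xi^2/2}f_N$ satisfies $|F_N|^2\le Ce^{8M}$ on the right half of $\Gamma$. By \eqref{pointwise}, $|F_N|^2\le C$ on the segment $[-ir,ir]$.

Seen from a fixed point of the right half-disc, its circular boundary has harmonic measure $\O(1/r)$. Since $M/r\to0$, the two-constants theorem shows that $F:=e^{\xi^2/2}f$ satisfies $|F|^2\le C$ for $\Re\xi\ge0$.

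We conclude by a Paley--Wiener argument as in \cite{CW}. For $\varepsilon>0$, the function $F(\xi)/(1+\varepsilon\xi)$ lies in the Hardy space $H^2$ of the right half-plane. Its restriction to $i\R$ is therefore the Fourier transform of a function supported in $(-\infty,0]$. As $\varepsilon\to0$, these restrictions converge to $F$ in $L^2(i\R)$. So $\supp\varphi\subset(-\infty,0]$ in \eqref{bargmann}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_kernel}]
Let $\Pi_N$ and $\Pi$ be the orthogonal projections of $\mathcal L$ onto $\HH_N$ and $\HH$. Let $e\in\mathcal L$, and let $e'$ be a weak limit point of $\Pi_Ne$. By Lemma \ref{lem_upper}, $e'\in\HH$. For $f\in\HH$ and $f_N$ as in Lemma \ref{lem_lower}, we have $\langle e-e',f\rangle=\lim\langle e-\Pi_Ne,f_N\rangle=0$. Hence $e'=\Pi e$, and $\Pi_N\to\Pi$ weakly.

The function $e_\omega:=\pi^{-1}e^{|\cdot|^2}1_{D(\omega,1)}$ represents evaluation at $\omega$ for functions holomorphic on $D(\omega,1)$. For $\xi,\omega$ in a compact set and $N$ large, the two reproducing kernels are therefore $\langle\Pi_Ne_\omega,e_\xi\rangle$ and $\langle\Pi e_\omega,e_\xi\rangle$. The first converges to the second. The convergence is locally uniform because $\omega\mapsto e_\omega$ is continuous in $\mathcal L$.
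\end{proof}

\section{Proof of the main theorems}\label{sec_proof}

The two theorems are proved together, with $\n:=1$ in the bulk.

\begin{proof}[Proof of Theorems \ref{thm_bulk} and \ref{thm_edge}]
Let $X$ be the configuration outside $D_N$. It determines the number $n$ of particles inside, and we denote their conditional correlation functions by $\rho^k_N(\cdot\mid X)$. On $D_N^k$, Fubini's theorem gives
\begin{align}\label{average}
\rho_N^k=\E\,\rho_N^k(\cdot\mid X).
\end{align}
Call $X$ \emph{good} if, given $X$, the whole configuration is typical with positive probability. By Lemma \ref{lem_typical} b), $X$ fails to be good with probability at most $e^{-\Lambda/3}$.

Applying Lemma \ref{lem_typical} a) to $k$ variables in turn, we see that $\rho_N^k(\cdot\mid X)\le(CN^{1+2/\alpha})^k$ for every $X$, at all points whose distance from $\partial D_N$ exceeds $r_0$. So the configurations that are not good contribute $o(1)$ to \eqref{average} at the points of interest. It remains to prove the stated limits for $\rho_N^k(\cdot\mid X)$, uniformly over good $X$. For this it suffices to treat an arbitrary sequence of good $X$. We complete each of them to a typical configuration $z_1,\dots,z_N$ and use the notation of Section \ref{sec_rigidity} for it.

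\emph{Step 1: Reduction to \eqref{det_ensemble}.} Let $s:=L/\lambda_N$ be the radius of $D_N$. Call a particle \emph{near} if it lies in $D(z_0,2s)$, and \emph{far} otherwise. By \eqref{count} there are at most $CL^2$ near particles. On $D(z_0,2s)^2$ the function $h$ varies by $\O(s^{\alpha/2})$, and $L^4s^{\alpha/2}\to0$. So the sum of $h$ over all pairs of near particles is constant up to $o(1)$, wherever the $n$ inner particles are placed in $D_N$. Similarly,
\begin{align}\label{near}
\Phi=\Phi_\far+\textup{const}+o(1)\ \text{ on }D_N,\qquad\Phi_\far:=NV+\sum_{z_i\ \far}h(\cdot,z_i).
\end{align}

For $z\in D(z_0,3s/2)$, we get from (A1), (A2) and \eqref{count}
\begin{align*}
|\Delta\Phi_\far(z)-\Delta\Phi_\far(z_0)|\le CNs^\alpha+Cs\sum_{z_i\ \far}|z_i-z_0|^{\alpha-3}\le CNs^\alpha .
\end{align*}
By \eqref{h_mean} and \eqref{count}, the near particles contribute $\O(Ns^\alpha)$ to $M_\ell\Delta\Phi(z_0)$. Hence Lemma \ref{lem_count} gives
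\begin{align*}
b:=\frac{\Delta\Phi_\far(z_0)}{4\lambda_N^2}\to1 .
\end{align*}

We use the coordinate $\xi$ defined by $z=z_0+\n\xi/(\sqrt b\,\lambda_N)$. It maps $D_N$ onto $\D=D(0,L')$ with $L':=\sqrt b\,L$. On $D(z_0,3s/2)$, the $z$-Laplacian of $\Phi_\far-|\xi|^2$ is $\O(Ns^\alpha)$, and $Ns^{2+\alpha}\to0$. Solving the Dirichlet problem on this disc, we find a holomorphic function $H$ with
\begin{align}\label{quadratic}
\Phi_\far=|\xi|^2+\Re H+o(1).
\end{align}
Put $A:=e^{-H/2}\prod_{z_i\in X}(z-z_i)$. This function is bounded and zero-free on $\D$. The conditional density of the inner particles equals the normalized density \eqref{det_ensemble} up to a uniform factor $1+o(1)$. The same is then true of the correlation functions. Since $b\to1$, it only remains to verify the hypotheses of Proposition \ref{prop_kernel}.

\emph{Step 2: The profile of $v$.} We claim that
\begin{align}\label{profile}
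v-m=q(\xi)+\O(\Lambda)\quad\text{on }D_N .
\end{align}
In the bulk this is Proposition \ref{prop_rigidity} a).

At the edge, $NQ$ equals $|\xi|^2/b$ plus a harmonic function plus $o(1)$ on $D_N$, because $\varrho$ is H\"older continuous. By \eqref{near}, \eqref{quadratic} and Proposition \ref{prop_rigidity} b), the function $(1-1/b)|\xi|^2$ is thus within $\O(\Lambda)$ of a harmonic function on $\D$. Comparing its value at $0$ with its mean over $|\xi|=L/2$ gives $|1-1/b|=\O(\Lambda/L^2)$. By \eqref{regular},
\begin{align*}
N\zeta=q(\xi)/b+\O(Ns^{2+\theta})=q(\xi)+\O(\Lambda)\quad\text{on }D_N .
\end{align*}
Now \eqref{profile} follows from Proposition \ref{prop_rigidity} b).

\emph{Step 3: The polynomial.} Let $\xi_1,\dots,\xi_n$ be the coordinates of the inner particles of the typical completion. They are distinct by (T2). Put $M:=\Lambda(\log L)^2$. Then $M=o(\sqrt{L'})$ and $n\le CL^2\le e^M$. By \eqref{near} and \eqref{quadratic}, there is a constant multiple $p$ of $\prod_j(\xi-\xi_j)$ such that $\Psi=Ap$ satisfies
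\begin{align}\label{Psi}
|\Psi(\xi)|^2e^{-|\xi|^2}=e^{m-u(z)+o(1)}\quad\text{on }\D .
\end{align}
Condition (i) follows from \eqref{profile} and the lower bound in \eqref{u_v}.

Since $n\le CL^2$, there is $r\in[L'/4,L'/2]$ at distance at least $c/L$ from all $|\xi_j|$. At a point of the corresponding circle $\Gamma$, the sum in \eqref{u_v} has at most $CN\ell^2=C\Lambda$ non-zero terms, each of size $\O(\log L)$. So $u\le m+q+C\Lambda\log L$ on $\Gamma$, which gives (ii).

Finally, divide \eqref{Psi} by $|\xi-\xi_j|^2$ and let $\xi\to\xi_j$. If $z_j$ is the corresponding particle, Lemma \ref{lem_levels} b) gives
\begin{align*}
|\Psi'(\xi_j)|^2e^{-|\xi_j|^2}=\frac1{b\lambda_N^2}\,e^{m-u_j(z_j)-h(z_j,z_j)+o(1)}\ge e^{-C\Lambda}.
\end{align*}
The bound on the distances in (iii) follows from the choice of $r$ and from (T4). Proposition \ref{prop_kernel} applies, and the proof is complete.
\end{proof}

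\section{Proof of the edge limit for the critical ensemble}\label{sec_critical}

\begin{proof}[Proof of Theorem \ref{thm_critical}]
By the Schur decomposition, the eigenvalue density is proportional to
\begin{align*}
\prod_{i<j}|z_i-z_j|^2\exp\Big[-N\sum_j|z_j|^2+\Big|\sum_jz_j\Big|^2-\Big|\sum_jz_j^2\Big|^2\Big].
\end{align*}
Write $z_j=y_j+\tau/\sqrt N$ with $\sum_jy_j=0$, and put $Y:=\sum_jy_j^2$. The exponent becomes $-N\sum_j|y_j|^2-|\tau^2+Y|^2$.

Let $x_1,\dots,x_N$ be the eigenvalues of a Ginibre matrix $J_0$ with entries of variance $1/N$, and let $x_*$ be their mean. If $\mathbb P_0$ denotes the law of the centered points $y_j=x_j-x_*$, then the law of $(y,\tau)$ is proportional to
\begin{align}\label{tilt}
e^{-|\tau^2+Y|^2}\,\mathbb P_0(dy)\,d\tau .
\end{align}
The variable $x_*$ is Gaussian with variance $N^{-2}$. So under $\mathbb P_0$ we have $Y=\Tr J_0^2+o(1)$ in probability. By the central limit theorem, $Y$ converges to a rotation invariant complex Gaussian $Y_\infty$ with $\E|Y_\infty|^2=2$.

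We apply Section \ref{sec_proof} to the points $x_j$, with $V=|z|^2$, $h=0$ and $z_0=1$. Along any sequence of good outer configurations $X$, the conditional law of the inner points $\sqrt N(x_j-1)$ is determinantal, and its kernel converges locally uniformly to $K_\edge$. This law therefore converges weakly to that of $\Xi$.

For typical configurations, $\sum_jx_j^2$ differs from $n+\sum_{x_j\in X}x_j^2$ by $\O(L^3/\sqrt N)$, and the latter is a function of $X$. Since also $\sqrt Nx_*\to0$ in probability, the pair $(\{\sqrt N(y_j-1)\},Y)$ converges under $\mathbb P_0$ to $(\Xi,Y_\infty)$ with independent components.

The integral $\int e^{-|\tau^2+Y|^2}d\tau=\int e^{-|\omega+Y|^2}(2|\omega|)^{-1}d\omega$ is bounded uniformly in $Y$. We may therefore pass to the limit in \eqref{tilt}, tested against bounded continuous functions of the shifted point process $\{\sqrt N(y_j-1)+\tau\}$. The theorem follows from
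\begin{equation*}
\E\,e^{-|\tau^2+Y_\infty|^2}=\tfrac13e^{-|\tau|^4/3}.\qedhere
\end{equation*}
\end{proof}

\end{document}
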